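\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}[thm]
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ol}{\overline}

\begin{document}

\title[Span zero and the pseudo-arc]{A short proof of the span zero characterization of the pseudo-arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hoehn and Oversteegen completed the classification of homogeneous plane continua by proving that the pseudo-arc is the only non-degenerate hereditarily indecomposable continuum of span zero. We give a short proof of their theorem which uses no graphs, folds or stairwells.

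The proof rests on the following fact. If $X$ is a hereditarily indecomposable continuum and $K \subset X \times \R$ is a continuum projecting onto $X$, then each neighborhood of $K$ contains the graph of a continuous function $X \to \R$. This fact also shows that every non-degenerate hereditarily indecomposable weakly chainable continuum is a pseudo-arc, which answers a question from their paper.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Compact metric spaces will be called \emph{compacta}, non-empty connected compacta \emph{continua}, and continuous functions \emph{maps}. A continuum with at least two points is \emph{non-degenerate}. A continuum is \emph{decomposable} or \emph{indecomposable} according to whether or not two of its proper subcontinua cover it. A compactum is \emph{hereditarily indecomposable} if it has no decomposable subcontinuum. Equivalently, of any two subcontinua which intersect, one contains the other.

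A space is \emph{homogeneous} if its homeomorphism group has a single orbit. The search for homogeneous plane continua began in 1920 with a problem of Knaster and Kuratowski \cite{KK20}. Two examples were found besides the circle: the pseudo-arc (Bing \cite{bing48}) and the circle of pseudo-arcs (Bing and Jones \cite{BJ59}). The next two theorems reduce the search to hereditarily indecomposable continua.

\begin{thml}[\cite{jones55}, \cite{BJ59}; see {\cite[Section 1]{HO16}}]
\label{thml:jones}
A decomposable homogeneous plane continuum admits an open map onto the circle whose fibers are pairwise homeomorphic indecomposable homogeneous continua. It is a circle if the fibers are points, and it is the circle of pseudo-arcs if they are pseudo-arcs.
\end{thml}

\begin{thml}[\cite{hagopian76}]
\label{thml:hagopian}
If a homogeneous plane continuum is indecomposable, then so are all of its subcontinua.
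\end{thml}

An \emph{$\e$-map} is a map whose fibers have diameter less than $\e$, and a continuum is \emph{arc-like} if it has an $\e$-map onto an arc for every $\e > 0$. All that we need to know about the pseudo-arc is Bing's characterization.

\begin{thml}[\cite{bing51}]
\label{thml:bing}
Up to homeomorphism there is exactly one non-degenerate hereditarily indecomposable arc-like continuum, namely the pseudo-arc.
\end{thml}

A continuum $X$ has \emph{span zero} if two maps $f,g: C \to X$ on a continuum $C$ must agree somewhere as soon as $f(C) \subseteq g(C)$. The notion goes back to Lelek \cite{lelek64}. Oversteegen and Tymchatyn connected it with homogeneity:

\begin{thml}[\cite{OT82}]
\label{thml:OT}
If a homogeneous plane continuum is indecomposable, then its span is zero.
\end{thml}

Span zero alone does not make a continuum arc-like \cite{hoehn11}. The step which remained was taken by Hoehn and Oversteegen, and our purpose is to give it a simpler proof.

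\begin{thm}[\cite{HO16}]
\label{thm:main}
Among non-degenerate continua, the pseudo-arc is characterized by being hereditarily indecomposable and having span zero.
\end{thm}

By Theorems \ref{thml:hagopian}, \ref{thml:OT} and \ref{thm:main}, an indecomposable homogeneous plane continuum is a point or a pseudo-arc. This applies in particular to the fibers in Theorem \ref{thml:jones}, and one arrives, as in \cite{HO16}, at the classification.

\begin{thm}[\cite{HO16}]
\label{thm:classification}
Each non-degenerate homogeneous plane continuum is homeomorphic to the circle, to the pseudo-arc, or to the circle of pseudo-arcs.
\end{thm}

The proof of Theorem \ref{thm:main} in \cite{HO16} approximates $X$ by a tree $T$ and obtains from span zero a separator of $T \times [0,1]$. The separator is put in a combinatorial normal form, called a stairwell, which is then taken apart by a sequence of folds. The outcome is a lifting theorem \cite[Theorem 20]{HO16}. A more convenient version appears in \cite{HO20}, but it is deduced from the original one, and we know of no other proof.

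We work in $X \times \R$ itself, and with a continuum in place of a separator. The statement to be proved (Theorem \ref{thm:section}) is the following.

\medskip\noindent
\textbullet\ Let $X$ be a hereditarily indecomposable continuum, and let $U$ be a neighborhood of a continuum $K \subset X \times \R$ which projects onto $X$. Then each point of $K$ lies on the graph of a map $X \to \R$ whose graph is contained in $U$.
\medskip

\noindent
In this form the statement can be proved by considering a minimal counterexample. Solutions over proper subcontinua are combined by taking convex combinations, maxima and minima, and no normal form is needed. Apart from Theorem \ref{thml:bing}, the proof of Theorem \ref{thm:main} quotes only textbook facts. In particular we do not need to know that continua of span zero are tree-like.

Because $K$ need not separate anything, the argument gives more. A continuum is \emph{weakly chainable} if some arc-like continuum maps onto it. The next result answers \cite[Question 3]{HO16}, and to our knowledge it is new.

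\begin{thm}
\label{thm:weak}
Every non-degenerate hereditarily indecomposable weakly chainable continuum is homeomorphic to the pseudo-arc.
\end{thm}

Several ingredients have earlier sources. The plan of obtaining an $\e$-map from a function whose graph lies in a prescribed open set is that of \cite{HO16}. Proposition \ref{prop:span} is a variant of \cite[Theorem 4]{HO16} and of the theorem of Oversteegen and Tymchatyn that span zero implies weak chainability \cite{OT84a}. The latter authors also proved Theorem \ref{thm:weak} for continua whose non-degenerate proper subcontinua are all pseudo-arcs \cite{OT84b}. The separation in Lemma \ref{lem:extend} is of the kind used by Krasinkiewicz and Minc \cite{KM77}, and the lattice argument in Lemma \ref{lem:patch} comes from the proof of the Stone--Weierstrass theorem \cite{stone48}. Taking the top point of each fiber, as we do in Claim \ref{claim:some}, is a familiar way to prove Rosenholtz's theorem on open images of arc-like continua \cite{rosenholtz74}.

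Section \ref{sec:notation} collects the standard facts we use. Section \ref{sec:span} produces $K$ and $U$ from span zero, and Section \ref{sec:sections} describes how functions with graphs in $U$ can be combined. The main theorems are proved in Section \ref{sec:applications}. In Section \ref{sec:discussion} we recover the lifting theorem of \cite{HO16} and pose two questions.

\section{Definitions and notation}
\label{sec:notation}

We regard each compactum $X$ as a subset of the Hilbert cube $H$, realized as a compact convex subset of $\ell^2$ with the norm metric $d$. The projection $X \times \R \to X$ is denoted by $\pi$. Limits of compact sets are taken in the Hausdorff metric. Recall that in a compactum every sequence of continua has a subsequence converging to a continuum.

The first three facts below can be found in \cite[Chapters 4 and 5]{nadler92}.

\begin{enumerate}[label=(\textbf{C\arabic*})]
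\item \label{C:cut} If $A$ and $B$ are closed in a compactum $Y$ and no component of $Y$ meets both, then $Y$ is the union of disjoint closed sets $E \supseteq A$ and $F \supseteq B$.
\item \label{C:bump} If $A$ is a proper closed subset of a continuum $Y$, then each component of $A$ meets the boundary of $A$. Consequently, if $Y$ is non-degenerate, the proper subcontinua through a given point have dense union in $Y$.
\item \label{C:min} A non-empty family of subcontinua of a compactum which is closed under intersections of decreasing sequences has a minimal member.
\item \label{C:hex} If $[0,1]^2$ is the union of closed sets $A$ and $B$, then $A$ contains a continuum joining the left and right sides, or $B$ contains a continuum joining the bottom and the top.
\end{enumerate}

Fact \ref{C:hex} is the Hex theorem \cite{gale79} in the limit: color the vertices of finer and finer grids according to whether they belong to $A$, and take a limit of winning paths.

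We also use an observation of Cook \cite{cook67}, and include its short proof.

\begin{lem}
\label{lem:cook}
Let $X$ be a hereditarily indecomposable compactum, let $L \subset X \times \R$ be a continuum, and let $p \in L$. If $Q$ is a continuum with $\pi(p) \in Q \subseteq \pi(L)$, then there is a continuum $M$ with $p \in M \subseteq L$ and $\pi(M) = Q$.
\end{lem}

\begin{proof}
We may assume $Q \neq \pi(L)$. Let $M_n$ be the component of $p$ in the set $\{q \in L: d(\pi(q),Q) \leq \frac1n\}$. For large $n$ this set is not all of $L$, so by \ref{C:bump} the continuum $\pi(M_n)$ has a point at distance $\frac1n$ from $Q$. As $\pi(M_n)$ meets $Q$, it must contain $Q$. The continua $M_n$ decrease, and $M = \bigcap_n M_n$ is as required.
\end{proof}

\section{Span and thin sets}
\label{sec:span}

Call a set $S \subseteq X \times \R$ \emph{$\e$-thin} if $d(x,x') < \e$ whenever $(x,t)$ and $(x',t)$ both belong to $S$. A map $X \to \R$ whose graph lies in an $\e$-thin set is an $\e$-map. The hypothesis of span zero enters only through the next proposition.

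\begin{prop}
\label{prop:span}
Let $X$ be a continuum of span zero and let $\e > 0$. Then some $\e$-thin open set $U \subseteq X \times \R$ contains a continuum $K$ with $\pi(K) = X$.
\end{prop}

\begin{proof}
Since $X$ is a continuum, for each $n$ there is a finite sequence of points which is $\frac1n$-dense in $X$ and has consecutive terms less than $\frac1n$ apart. Joining these by segments gives paths $\alpha_n: [0,1] \to H$ whose images converge to $X$. Put
\begin{align*}
A_{n,m} &= \{(s,t) \in [0,1]^2: d(\alpha_n(s),\alpha_m(t)) \leq \e/3\}, \\
B_{n,m} &= \{(s,t) \in [0,1]^2: d(\alpha_n(s),\alpha_m(t)) \geq \e/3\}.
\end{align*}

Suppose that for each $m$ there is $n \geq m$ such that $B_{n,m}$ contains a continuum joining the bottom and the top of the square. A subsequence of the images of these continua under the maps $\alpha_n \times \alpha_m$ converges to a continuum $Z \subseteq X \times X$. The second coordinate projection maps $Z$ onto $X$, and it differs from the first by at least $\e/3$ at each point of $Z$. This contradicts span zero.

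Hence, by \ref{C:hex}, there is an $m$ such that for all $n \geq m$ the set $A_{n,m}$ contains a continuum $C_n$ joining the left and right sides. A subsequence of the continua $\{(\alpha_n(s),t): (s,t) \in C_n\}$ converges to a continuum $K \subseteq X \times [0,1]$. We have $\pi(K) = X$, and $d(x,\alpha_m(t)) \leq \e/3$ for $(x,t) \in K$. Extend $\alpha_m$ to a map $\R \to H$, and let $U = \{(x,t) \in X \times \R: d(x,\alpha_m(t)) < \e/2\}$.
\end{proof}

\section{Sections}
\label{sec:sections}

In this section $X$ is a hereditarily indecomposable compactum and $U$ is an arbitrary open subset of $X \times \R$.

\begin{defn}
Let $P \subseteq X$ be closed. A \emph{section over $P$} is a map $h: X \to \R$ such that $(x,h(x)) \in U$ for all $x \in P$. The points $(x,h(x))$ with $x \in P$ are said to \emph{lie on} this section. When another open set $U'$ takes the place of $U$, we speak of \emph{$U'$-sections}.
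\end{defn}

By the Tietze theorem, it suffices to define a section over $P$ on the set $P$. Sections have the following properties.

\begin{enumerate}[label=(\textbf{S\arabic*})]
\item \label{S:open} If $h$ is a section over $P$, there is $\eta > 0$ such that for every constant $c$ with $|c| < \eta$, the map $h + c$ is a section over the closed $\eta$-neighborhood of $P$. In particular, the points lying on sections over $P$ form an open subset of $P \times \R$.
\item \label{S:lattice} The maximum and the minimum of finitely many sections over $P$ are sections over $P$.
\item \label{S:comp} If there is a section over each component of $P$, then there is one over $P$.
\end{enumerate}

Property \ref{S:open} holds by compactness, and \ref{S:lattice} is clear. For \ref{S:comp}, note that by \ref{S:open} and \ref{C:cut} each component is contained in a closed and open subset of $P$ over which there is a section. Cover $P$ by finitely many such subsets, make them disjoint, and paste the sections together.

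\begin{defn}
For maps $g,h: X \to \R$, let $W(g,h)$ be the set of all $x \in X$ such that the closed vertical segment from $(x,g(x))$ to $(x,h(x))$ is contained in $U$. Two sections $g$ and $h$ over a continuum $Q$ are \emph{linked over $Q$} if there are sections $g = h_0,h_1,\ldots,h_k = h$ over $Q$, with $k \geq 1$, such that each of the sets $W(h_{i-1},h_i)$ meets $Q$.
\end{defn}

The set $W(g,h)$ is open in $X$, and being linked over $Q$ is an equivalence relation on the sections over $Q$.

\begin{lem}
\label{lem:link}
Let $M \subset U$ be a continuum, let $Q = \pi(M)$, and suppose that every point of $M$ lies on a section over $Q$. Then any two sections over $Q$ whose graphs meet $M$ are linked over $Q$.
\end{lem}

\begin{proof}
To each equivalence class associate the set of points of $Q \times \R$ which lie on its members. These sets are pairwise disjoint, since sections through a common point are linked. They are open in $Q \times \R$, since by \ref{S:open} a section $h$ is linked to $h + c$ for all small $c$. They cover the connected set $M$, so only one of them meets $M$.
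\end{proof}

The next lemma is our main use of hereditary indecomposability.

\begin{lem}
\label{lem:extend}
Let $Q \subseteq P$ be subcontinua of $X$, let $g$ be a section over $P$, and let $h$ be a section over $Q$. If $g$ and $h$ are linked over $Q$, then some section over $P$ agrees with $h$ on $Q$.
\end{lem}

\begin{proof}
Whether $W(h_{i-1},h_i)$ meets $Q$ depends only on the restrictions of the two maps to $Q$. So, by induction on $k$, we may assume that $W = W(g,h)$ meets $Q$. The open set $N = \{x \in X: (x,h(x)) \in U\}$ contains $Q \cup W$.

A component of $P \sm W$ cannot contain $Q$. Therefore, if it meets $Q$, it is contained in $Q$ and misses $P \sm N$. By \ref{C:cut}, $P \sm W$ is the union of disjoint closed sets $E \supseteq Q \sm W$ and $F \supseteq P \sm N$. Note that $F \cap Q = \emptyset$. Choose a map $\lambda: X \to [0,1]$ equal to $1$ on $E \cup Q$ and to $0$ on $F$, and put
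\[ f = \lambda h + (1-\lambda) g. \]
Then $f = h$ on $E \cup Q \subseteq N$, and $f = g$ on $F$. For $x \in W$ the point $(x,f(x))$ belongs to a vertical segment contained in $U$. Thus $f$ is a section over $P$.
\end{proof}

By applying this lemma to a smaller open set, we can control a section at two points at once. Given $y,z \in X$ which lie in a common continuum, the continua containing both points are nested, so there is a smallest one.

\begin{lem}
\label{lem:two}
Let $y \neq z$ be points of a continuum $Q \subseteq X$, and let $R \subseteq Q$ be the smallest continuum containing both. Suppose that a section $g$ over $Q$ and a section $h$ over $R$ are linked over $R$, and that $g(y) < b$. Then there is a section $f$ over $Q$ with $f(y) < b$ and $f(z) = h(z)$.
\end{lem}

\begin{proof}
Let $h_0,\ldots,h_k$ link $g$ to $h$ over $R$. By \ref{C:bump}, each of the open sets $W(h_{i-1},h_i)$ meets a proper subcontinuum of $R$ containing $z$. These $k$ subcontinua are nested; let $R'$ be the largest. By the choice of $R$ we have $y \notin R'$.

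The open set $U' = U \sm (\{y\} \times [b,\infty))$ differs from $U$ only over $y$. Hence $h_0,\ldots,h_k$ link $g$ to $h$ over $R'$ with respect to $U'$. Moreover $g$ is a $U'$-section over $Q$. By Lemma \ref{lem:extend}, some $U'$-section $f$ over $Q$ agrees with $h$ on $R'$. Then $f(y) < b$ and $f(z) = h(z)$.
\end{proof}

Control at two points is enough to patch sections together across an open set.

\begin{lem}
\label{lem:patch}
Let $P \subseteq X$ be a continuum, let $V$ be a non-empty relatively open subset of $P$, and let $a < b$ satisfy $\ol{V} \times (a,b) \subseteq U$. Suppose that for each component $Q$ of $P \sm V$ and all $y,z \in Q \cap \ol{V}$ there is a section $f_{y,z}$ over $Q$ with
\[ f_{y,z}(y) < b \quad \text{and} \quad f_{y,z}(z) > a. \]
Then every point of $V \times (a,b)$ lies on a section over $P$.
\end{lem}

\begin{proof}
Let $Q$ be a component of $P \sm V$. The compact set $D = Q \cap \ol{V}$ is non-empty by \ref{C:bump}. For fixed $z \in D$, finitely many of the open sets $\{f_{y,z} < b\}$, $y \in D$, cover $D$. The minimum $f_z$ of the corresponding sections satisfies $f_z < b$ on $D$ and $f_z(z) > a$. In turn, finitely many of the sets $\{f_z > a\}$ cover $D$, and the maximum of the corresponding $f_z$ maps $D$ into $(a,b)$. By \ref{S:lattice}, this maximum is a $U'$-section over $Q$, where $U'$ is the open set
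\[ U' = U \sm \bigl( \ol{V} \times (\R \sm (a,b)) \bigr). \]
By \ref{S:comp} there is a $U'$-section $f$ over $P \sm V$. It maps $\ol{V} \sm V$ into $(a,b)$.

Given $(x,t) \in V \times (a,b)$, the Tietze theorem provides a map $\ol{V} \to (a,b)$ which agrees with $f$ on $\ol{V} \sm V$ and sends $x$ to $t$. Together with the restriction of $f$ to $P \sm V$, it defines a section over $P$ through $(x,t)$.
\end{proof}

\section{Applications}
\label{sec:applications}

The lemmas above combine to give the statement announced in the Introduction.

\begin{thm}
\label{thm:section}
Let $X$ be a hereditarily indecomposable compactum, let $U \subseteq X \times \R$ be open, and let $K \subset U$ be a continuum. Then every point of $K$ lies on a section over $\pi(K)$.
\end{thm}

\begin{proof}
Call a subcontinuum $P$ of $\pi(K)$ \emph{good} if every point of $K \cap \pi^{-1}(P)$ lies on a section over $P$, and \emph{bad} otherwise. Singletons are good. Suppose that $\pi(K)$ is bad.

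The intersection $P$ of a decreasing sequence of bad continua $P_n$ is bad. Indeed, choose $(x_n,t_n) \in K \cap \pi^{-1}(P_n)$ lying on no section over $P_n$. We may assume that these points converge to a point $(x,t) \in K \cap \pi^{-1}(P)$. If $h$ were a section over $P$ through $(x,t)$, then by \ref{S:open}, for large $n$, the map $h + (t_n - h(x_n))$ would be a section over $P_n$ through $(x_n,t_n)$.

By \ref{C:min} there is therefore a bad continuum $P$ all of whose proper subcontinua are good. It is non-degenerate. Fix a point $p \in K \cap \pi^{-1}(P)$ which lies on no section over $P$. Let $\mathcal{M}$ be the family of all continua $M$ with $p \in M \subseteq K$ and $\pi(M) \subsetneq P$, and let $L$ be the closure of $\bigcup \mathcal{M}$. Then $L$ is a subcontinuum of $K$. By Lemma \ref{lem:cook}, $\pi(L)$ contains every proper subcontinuum of $P$ through $\pi(p)$, so $\pi(L) = P$ by \ref{C:bump}.

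\begin{claim}
\label{claim:none}
No point of $L$ lies on a section over $P$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:none}]
\renewcommand{\qedsymbol}{$\square$ (Claim \ref{claim:none})}
Otherwise, by \ref{S:open}, some section $g$ over $P$ passes through a point of some $M \in \mathcal{M}$. The continuum $Q = \pi(M)$ is good. So there is a section $h$ over $Q$ through $p$, and by Lemma \ref{lem:link} it is linked to $g$ over $Q$. Lemma \ref{lem:extend} now gives a section over $P$ through $p$, contrary to the choice of $p$.
\end{proof}

\begin{claim}
\label{claim:some}
Some point of $L$ lies on a section over $P$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:some}]
\renewcommand{\qedsymbol}{$\square$ (Claim \ref{claim:some})}
For $x \in P$ let $u(x) = \max\{t: (x,t) \in L\}$. Choose $\delta > 0$ so that $\{x\} \times [t-\delta,t+\delta] \subset U$ for all $(x,t) \in L$, and choose $a < \inf u < b$ with $b - a < \delta$. The set
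\[ \{x \in P: u(x) < b\} = P \sm \pi \bigl( L \cap (X \times [b,\infty)) \bigr) \]
is non-empty and open in $P$, so it contains the closure of a non-empty relatively open set $V \subseteq P$. We have $a < u < b$ on $\ol{V}$, and hence $\ol{V} \times (a,b) \subseteq U$. Since $V \times (a,b)$ meets $L$, it suffices to verify the hypothesis of Lemma \ref{lem:patch}.

Let $Q$ be a component of $P \sm V$, and let $y,z \in Q \cap \ol{V}$. All subcontinua of $Q$ are good. If $y = z$, a section over $Q$ through $(z,u(z))$ will do.

If $y \neq z$, let $R \subseteq Q$ be the smallest continuum containing $y$ and $z$. By Lemma \ref{lem:cook} there is a continuum $M \subseteq L$ with $(z,u(z)) \in M$ and $\pi(M) = R$. It contains a point $(y,t)$, and necessarily $t \leq u(y) < b$. Take a section $g$ over $Q$ through $(y,t)$ and a section $h$ over $R$ through $(z,u(z))$. Because $R$ is good, Lemma \ref{lem:link} shows that $g$ and $h$ are linked over $R$. By Lemma \ref{lem:two} there is a section $f$ over $Q$ with $f(y) < b$ and $f(z) = u(z) > a$, as required.
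\end{proof}

The two claims contradict each other, so $\pi(K)$ is good.
\end{proof}

Both characterizations of the pseudo-arc follow at once.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be a non-degenerate hereditarily indecomposable continuum of span zero, and let $0 < \e < \operatorname{diam} X$. Take $K$ and $U$ from Proposition \ref{prop:span}. By Theorem \ref{thm:section} there is a map $h: X \to \R$ whose graph lies in $U$. Since $U$ is $\e$-thin, $h$ is an $\e$-map. In particular it is not constant, so $h(X)$ is an arc. Thus $X$ is arc-like, and it is a pseudo-arc by Theorem \ref{thml:bing}.

For the converse it suffices to recall why an arc-like continuum $X$ has span zero \cite{lelek64}. Let $f,g: C \to X$ be maps on a continuum with $f(C) \subseteq g(C)$, and let $h: X \to [0,1]$ be an $\e$-map. The function $h \circ g - h \circ f$ is non-negative where $h \circ g$ is largest and non-positive where $h \circ g$ is smallest. So it vanishes at some $c \in C$, and then $d(f(c),g(c)) < \e$. As $\e$ is arbitrary and $C$ is compact, $f$ and $g$ agree somewhere.
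\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Let $\varphi$ map an arc-like continuum $Y$ onto a non-degenerate hereditarily indecomposable continuum $X$, and let $0 < \e < \operatorname{diam} X$. By uniform continuity of $\varphi$, if $g: Y \to [0,1]$ is a $\delta$-map with $\delta$ small enough, then the continuum
\[ K = \{(\varphi(y),g(y)): y \in Y\} \]
is $\e$-thin. Some open neighborhood $U$ of $K$ is $\e$-thin as well. If not, there would be points $(x_n,t_n)$ and $(x_n',t_n)$ within $\frac1n$ of $K$ with $d(x_n,x_n') \geq \e$, and passing to a limit would contradict the thinness of $K$. Since $\pi(K) = X$, Theorem \ref{thm:section} gives an $\e$-map of $X$ onto an arc. Theorem \ref{thml:bing} completes the proof.
\end{proof}

\section{Discussion and questions}
\label{sec:discussion}

In Proposition \ref{prop:span}, span zero was applied only to a continuum $Z \subseteq X \times X$ whose second projection is all of $X$. So our proof also yields the version of Theorem \ref{thm:main} for surjective semispan zero \cite[Theorem 1$'$]{HO16}.

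Although we did not need it, the lifting theorem for separators also follows from Theorem \ref{thm:section}. (For a related intermediate value theorem for certain polynomials over hereditarily indecomposable spaces, see Dow and Hart \cite{DH00}.)

\begin{cor}
\label{cor:separator}
Let $X$ be a hereditarily indecomposable compactum, and let $S \subset X \times (0,1)$ be a compact set which separates $X \times \{0\}$ from $X \times \{1\}$ in $X \times [0,1]$. Then each open set $U$ with $S \subseteq U \subseteq X \times (0,1)$ contains the graph of a map $X \to (0,1)$.
\end{cor}

\begin{proof}
By \ref{S:comp} we may assume that $X$ is a continuum. The distance to $S$, taken with opposite signs on the two sides of the separation, is a map on $X \times [0,1]$ with zero set $S$, negative on $X \times \{0\}$ and positive on $X \times \{1\}$. Extend it to a map $\psi: H \times [0,1] \to \R$, and let $\alpha_n: [0,1] \to H$ be paths whose images converge to $X$.

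For large $n$ the function $\psi_n(s,t) = \psi(\alpha_n(s),t)$ is negative on the bottom of the square and positive on the top, so no continuum in $\{|\psi_n| \geq \frac1n\}$ joins these two sides. By \ref{C:hex}, some continuum $C_n \subseteq \{|\psi_n| \leq \frac1n\}$ joins the left and right sides. A subsequence of the continua $\{(\alpha_n(s),t): (s,t) \in C_n\}$ converges to a continuum $K \subseteq S$ with $\pi(K) = X$. Now apply Theorem \ref{thm:section}.
\end{proof}

Given a map $f$ from $X$ to a graph $G$, any set separating the two ends of $G \times [0,1]$ contains a closed one, and this can be pulled back by $f \times \mathrm{id}$. In this way Corollary \ref{cor:separator} gives the forward implication of \cite[Theorem 20]{HO16}, on which the classification of hereditarily equivalent plane continua \cite{HO20} also depends.

\bigskip
The order of the real line is used in Lemma \ref{lem:patch} and in the definition of the function $u$. We do not know how much of it is needed.

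\begin{question}
Does Theorem \ref{thm:section} remain true when $\R$ is replaced by a tree?
\end{question}

Whether the pseudo-arc is the only non-degenerate homogeneous hereditarily indecomposable continuum, planar or not, is a problem of Jones (see \cite[Question 1]{HO16}). By Theorem \ref{thm:weak}, it is equivalent to the following.

\begin{question}
Is every homogeneous hereditarily indecomposable continuum weakly chainable?
\end{question}

\end{document}
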